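\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\let\mc\mathcal
\let\der\partial
\let\le\leqslant
\let\ge\geqslant
\let\na\nabla
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spf}{Spf}

\begin{document}

\title[Integral solutions of isomonodromy equations]
{Unit roots and integral solutions\\ of isomonodromy equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a nonabelian analog of the description of bounded solutions of Gauss--Manin equations by unit roots. The isomonodromic deformation of a linear differential equation has $p$-integral Taylor coefficients if and only if all solutions of the linear equation do. We prove this for Painlev\'e~VI and Garnier systems under a digit condition on the exponents, and for connections of rank $r<2\sqrt g$ on curves of genus $g$, in both cases under nondegeneracy conditions on the reduction. Over a local field and for rational exponents, the integral deformations are algebraic modulo every power of $p$.

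As an application we show that the Lam--Litt integrality conjecture for isomonodromy equations of rank $r$ in genera $g\ge r^2$, at all initial conditions, is equivalent to the Grothendieck--Katz conjecture in rank $r$.
\end{abstract}

\maketitle

{\small\noindent
{\it Key words\/}: Schlesinger equations; KZ equations; unit roots; $p$-curvature; stratified bundles.

\noindent
{\it 2020 Mathematics Subject Classification\/}: 12H25 (14H60, 32G34, 34M56)\par}

{\small\tableofcontents\par}

\section{Introduction}

One of Dwork's discoveries \cite{Dw} is that the equation for the periods of the Legendre family has, up to a factor, just one bounded solution in an ordinary residue disc. These solutions span the unit root subbundle of the Gauss--Manin connection. That subbundle has a second description, which does not mention the family: it consists of the classes of those differentials whose primitives on the curve have bounded expansions, see \cite{K3}. Thus boundedness in the moduli of the curve is equivalent to boundedness along the curve.

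Varchenko and Zudilin \cite{VZ} construct this subbundle for the simplest KZ connection from congruences for $p^s$-approximations of periods. They stress that the complex connection has no such subbundle, and they expect, after Dwork, that boundedness singles it out.

The purpose of this paper is to carry the equivalence over to nonabelian cohomology. There a cohomology class is replaced by a linear differential equation, and the Gauss--Manin connection by the nonlinear equations of isomonodromy. The basic example is the Fuchsian system
\begin{equation}\label{Fu}
\frac{dY}{dx}=\sum_{i=1}^n\frac{A_i}{x-a_i}\,Y
\end{equation}
together with the Schlesinger equations
\begin{equation}\label{Sch}
dA_i(z)=-\sum_{j\ne i}\,[A_i(z),A_j(z)]\,d\log(z_i-z_j),\qquad A_i(a)=A_i .
\end{equation}
For traceless $2\times2$ matrices these are the Garnier systems, and $n=3$ gives Painlev\'e~VI. The KZ equations of \cite{VZ} are a triangular special case.

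Let $R$ be a complete discrete valuation ring of characteristic $0$ with uniformizer $\pi$, fraction field $L$, and perfect residue field $k$ of characteristic $p$. We say that a linear system \emph{has integral solutions} if its fundamental matrix, normalized by $Y(x_0)=1$, has entries in $R[[x-x_0]]$. Here $x_0$ is any point that is nonsingular modulo $\pi$, and $R$ is enlarged if there is none. For $\theta\in\Z_p$ let $[\theta]_s$ be the integer in $[0,p^s)$ congruent to $\theta$ modulo $p^s$.

\begin{thm}\label{thm S}
Let $p$ be odd, $n\ge3$, and let $a_1,\dots,a_n\in R$ be distinct modulo $\pi$. Let $A_1,\dots,A_n\in\mathfrak{sl}_2(R)$ and $A_\infty=-\sum A_i$ have eigenvalues $\pm\theta_i/2$ with $\theta_i\in\Z_p$. Assume that only scalar matrices commute with all $A_i \bmod\pi$, and that for every $s\ge1$
\begin{equation}\label{dig}
\text{no sum }\ [\pm\theta_1]_s+\dots+[\pm\theta_n]_s+[\pm\theta_\infty]_s\ \text{ is an odd number }\le p^s.
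\end{equation}
Then the solution of \eqref{Sch} has entries in $R[[z-a]]$ if and only if the system \eqref{Fu} has integral solutions.
\end{thm}

The signs in \eqref{dig} are independent. Suppose that the $\theta_i$ are rational with denominators $m_i$. Then \eqref{dig} holds for all large $p$ and all $s$ as soon as
\begin{equation}\label{rat}
\sum_{i\,:\,m_i>1}\frac1{m_i}>1,
\end{equation}
see Lemma \ref{lem dig}.

More generally, let $X$ be a smooth projective curve of genus $g$ over $R$. Let $D$ be a union of disjoint sections, possibly empty, with $2g-2+\deg D>0$. Let $(E,\na)$ be a vector bundle of rank $r$ with a connection having logarithmic poles on $D$. A bar denotes reduction modulo $\pi$. We call $\bar E$ \emph{simple} if its horizontal endomorphisms are scalars. We denote by $\delta(\bar E)\ge0$ the largest degree of a subsheaf of $\End\bar E$. The connection has a formal isomonodromic deformation over the moduli of $(X,D)$, whose integrality is defined in Section \ref{sec def}.

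\begin{thm}\label{thm C}
Assume that $\bar E$ is simple, $p\nmid r$, and $\delta(\bar E)<p\,(g-\lfloor r^2/4\rfloor)$. Then the isomonodromic deformation of $(E,\na)$ is integral if and only if $(E,\na)$ has integral solutions.
\end{thm}

For an absolutely irreducible connection of rank $r<2\sqrt g$ over a number field, the assumptions hold at all but finitely many primes. Neither theorem assumes a Frobenius structure or ordinary reduction.

The next statement is a local counterpart of the principle that integral solutions are algebraic.

\begin{thm}\label{thm A}
In Theorem \ref{thm S} or Theorem \ref{thm C}, assume that $k$ is finite and that the eigenvalues of the residues lie in $\Q\cap\Z_p$. If the deformation is integral, then it is algebraic modulo every power of $\pi$.
\end{thm}

Lam and Litt \cite{LL1} conjecture that three properties of a formal solution of an algebraic differential equation at a nonsingular point are equivalent. The first is algebraicity. The second is that the coefficients lie in a finitely generated ring. The third is that the coefficients of degree at most $\omega(p)$ are $p$-integral, for some function with $\omega(p)/p\to\infty$. They prove this for isomonodromy equations when the initial condition is a Picard--Fuchs equation. They also show \cite[\S1.2]{LL1} that the case of isomonodromy in rank $r$ and all genera $g\gg r$ implies the Grothendieck--Katz conjecture in rank $r$. The latter says that a connection whose $p$-curvature vanishes for almost all $p$ has finite monodromy. We prove the converse implication.

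\begin{thm}\label{thm G}
Let $(X,D,E,\na)$ be defined over a finitely generated field of characteristic $0$. Assume one of the following:
\begin{enumerate}
\item[(a)] $r^2\le g$;
\item[(b)] $r^2<4g$, and the horizontal endomorphisms of $E$ are scalars;
\item[(c)] the connection is \eqref{Fu} with $n\ge3$ and $A_i\in\mathfrak{sl}_2$, only scalars commute with all $A_i$, and the $\theta_i$ are rational and satisfy \eqref{rat}.
\end{enumerate}
Then for all but finitely many primes $p$ the following are equivalent:
\begin{enumerate}
\item[(i)] the $p$-curvature of $(E,\na)$ vanishes;
\item[(ii)] the isomonodromic deformation is $p$-integral up to degree $p$;
\item[(iii)] the isomonodromic deformation is $p$-integral up to degree $p^2-1$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor G}
In cases {\rm(a)--(c)}, the Grothendieck--Katz conjecture for $(E,\na)$ implies the Lam--Litt conjecture for its isomonodromic deformation. In particular, the Grothendieck--Katz conjecture in rank $r$ is equivalent to the Lam--Litt conjecture for the rank $r$ isomonodromy foliations over the moduli spaces $\mc M_g$, $g\ge r^2$.
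\end{cor}

We do not prove either conjecture in general. Unconditional cases are listed in Corollary \ref{cor U}.

The passage from the linear equation to the nonlinear one is the familiar regluing by Taylor series, recalled in Section \ref{sec 2}. The content of Theorems \ref{thm S}, \ref{thm C}, \ref{thm G} is the opposite direction. In Section \ref{sec 3} we look at the first divided derivative that fails to be integral on the total space of the deformation. Its leading term is a field of commuting endomorphisms, and it descends under a power of Frobenius. In Section \ref{sec 4} the Kodaira--Spencer map forces these endomorphisms to span a bundle of large degree. Frobenius multiplies that degree by $p^s$, which leads to a contradiction. Theorem \ref{thm A} is proved in Section \ref{sec 5}, and Theorem \ref{thm G} in Section \ref{sec 6}.

Two ingredients have close antecedents. The obstruction in degree $p$ is a form of the nonabelian Katz formula for the $p$-curvature of the isomonodromy foliation, see \cite{Me,LL1,LL2,Ba}. The idea of playing a vanishing Kodaira--Spencer class against a count of sections, with a threshold near $2\sqrt g$, is due to Landesman and Litt \cite{LaL}, who apply it to Harder--Narasimhan filtrations over $\mathbb C$.

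\section{Divided derivatives and deformations}\label{sec 2}

\subsection{Connections with integral solutions}

After enlarging $R$ we may cover $X$ by two affine open sets $U,V$ so that $W=U\cap V$ meets $\bar X$, misses $D$, and has an \'etale coordinate $x$. On $W$ we write $\na$ for the derivative along $\der=\der/\der x$, and put
\[
\na^{[m]}=\na^m/m!\,,\qquad \der^{[m]}=\der^m/m!\,.
\]
An operator on $E_L$ is \emph{integral} if it preserves $E$. Let $\nu\le\infty$ be the least $m$ for which $\na^{[m]}$ is not integral.

\begin{lem}\label{lem nu}
The number $\nu$ does not depend on $W$ or $x$. It equals $\infty$ or $p^s$ with $s\ge1$. If $x$ is a local equation of a component of $D$ and $m<\nu$, then $x^m\na^{[m]}=\binom{x\na}m$ preserves $E$ near that component. The connection has integral solutions if and only if $\nu=\infty$.
\end{lem}

\begin{proof}
Since $\bar X$ is integral, a section of $E_L$ lies in $E$ as soon as it does so at the generic point of $\bar X$, or in the completion at one point of $\bar X$. The Taylor isomorphism $\sum_m h^m\na^{[m]}$ is independent of the coordinate, and a change of coordinate replaces $h$ by an invertible integral power series in $h$. This gives the first and third claims.

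If $m>1$ is not a power of $p$, then some $\binom mj$ with $0<j<m$ is prime to $p$. The identity $\na^{[j]}\na^{[m-j]}=\binom mj\na^{[m]}$ gives the second claim.

Let $G_m$ be the matrix of $\na^{[m]}$ applied to a frame. Then $\sum G_m(x_0)(x-x_0)^m$ is the inverse of the fundamental matrix, so $\nu=\infty$ gives integral solutions. Conversely, in an integral horizontal frame $\na^{[m]}$ becomes $\der^{[m]}$, which is integral.
\end{proof}

\subsection{The isomonodromic deformation}\label{sec def}

Let $t=(t_1,\dots,t_d)$ and $\der_j=\der/\der t_j$. A formal deformation $(\mc X,\mc D)$ of $(X,D)$ over $R[[t]]$ is glued from the constant families $\hat U=U\times\Spf R[[t]]$ and $\hat V=V\times\Spf R[[t]]$. The completions are $t$-adic, and the rule for functions is
\[
f_U=\sum_m v^m\der^{[m]}f_V,\qquad v=\sum_j t_jv_j+\dots\ \in\ (t)\,\OO(W)[[t]].
\]
We assume that the deformation is versal, that is, the cocycles $v_j\der$ span $H^1(X,T_X(-D))$.

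The isomonodromic deformation of $(E,\na)$ is the bundle over $L[[t]]$ glued from the constant ones by
\begin{equation}\label{S}
e_U=Se_V,\qquad S=\sum_m v^m\na^{[m]}.
\end{equation}
We have
\begin{equation}\label{Sid}
\na S=(1+\der v)\,S\na,\qquad \der_j\circ S=S\circ\der_j+(\der_jv)\,S\na .
\end{equation}
Hence the constant connections glue to a flat logarithmic connection on the total space. Any flat logarithmic extension of $(E,\na)$ over $L[[t]]$ is isomorphic to this one, as one sees by parallel transport in $t$ on each chart.

\begin{defn}\label{defn int}
The deformation is \emph{integral} if it comes from a bundle with relative connection over $R[[t]]$ extending $(E,\na)$. Explicitly, there should be $\phi_U\in\End(E|_U)_L[[t]]$ and $\phi_V\in\End(E|_V)_L[[t]]$, equal to $1$ at $t=0$, such that
\begin{equation}\label{model}
\na^U=\phi_U\na\phi_U^{-1},\qquad \na^V=\phi_V\na\phi_V^{-1},\qquad S'=\phi_US\phi_V^{-1}
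\end{equation}
have integral coefficients. It is \emph{integral up to degree $M$} if this can be achieved for the monomials in $t$ of degree at most $M$.
\end{defn}

Versal families are pullbacks of each other, so the definition does not depend on the family. Taking $\phi_U=\phi_V=1$ gives the following.

\begin{lem}\label{lem easy}
The deformation is integral up to degree $\nu-1$. It is integral if $\nu=\infty$. \qed
\end{lem}

\subsection{Schlesinger equations}

For the system \eqref{Fu} we take $X=\PP^1$, $D=\{a_1,\dots,a_n,\infty\}$, $U=\mathbb A^1$, and $V=\PP^1-\{a_1,\dots,a_n\}$. We put $v=\sum t_jv_j$, where the $v_j\in R[x]$ satisfy $v_j(a_i)=\delta_{ij}$. Then $\mc X$ is the projective line with the marked points $z_i=a_i+t_i$ and $\infty$. Equations \eqref{Sch} say that
\begin{equation}\label{tot}
d-\sum_i A_i(z)\,d\log(x-z_i)
\end{equation}
is flat.

\begin{lem}\label{lem Sch}
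The coefficients of $A_i(z)$ of degree less than $\nu$ are integral. If the $A_i(z)$ are integral, or integral up to degree $M$, then so is the deformation.
\end{lem}

\begin{proof}
The second claim holds because \eqref{tot} is a model of the deformation.

The bundle glued by \eqref{S} is a deformation of a trivial bundle on $\PP^1$, hence is trivial. It has a unique frame equal to the constant frame at $\infty\in V$. Modulo $(t)^\nu$ the bundle, this frame, and the relative connection are defined over $R$. In this frame the flat connection differs from an expression of the form \eqref{tot} by $\sum B_j\,dt_j$, with $B_j$ regular on $\PP^1$ and zero at $\infty$. So $B_j=0$, and the residues give the solution of \eqref{Sch}.
\end{proof}

\subsection{A lifting lemma}

Consider the condition
\begin{equation}\label{H}
\text{every horizontal endomorphism of $\bar E$ lifts to one of $E$.}
\end{equation}
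It holds when $\bar E$ is simple.

\begin{lem}\label{lem lift}
Assume \eqref{H}. Let $a\in\End(E|_U)_L$ and $b\in\End(E|_V)_L$ be such that $[\na,a]$, $[\na,b]$, and $a-b$ are integral. Then there is a horizontal endomorphism $e$ of $E_L$ such that $a-e$ and $b-e$ are integral.
\end{lem}

\begin{proof}
Let $l\ge0$ be minimal with $\pi^la$ and $\pi^lb$ integral. If $l>0$, their reductions are horizontal and agree on $\bar W$. Lift the resulting endomorphism of $\bar E$ to a horizontal $e'$, and subtract $\pi^{-l}e'$ from $a$ and $b$. This lowers $l$.
\end{proof}

\section{On first denominators}\label{sec 3}

An extension of $R$ does not change $\nu$ and preserves integrality of the deformation. So in Sections \ref{sec 3} and \ref{sec 4} we assume that $k$ is algebraically closed.

\subsection{Horizontal endomorphisms of level $N$}

Let $N=p^s\le\nu$ with $s\ge1$, and let $F$ be the $N$-th power Frobenius of $\bar X$. Let $\mc A_N\subset\End\bar E$ be the sheaf of those sections that commute, at the generic point, with $\na^{[m]}$ for all $m<N$. Equivalently, they commute with the Taylor isomorphism modulo $h^N$, so $\mc A_N$ does not depend on the coordinate.

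We make $\mc A_N$ an $\OO_{\bar X}$-algebra by $f\cdot b=f^Nb$. It is then a subbundle of $F_*\End\bar E$.

\begin{lem}\label{lem Wr}
The map $F^*\mc A_N\to\End\bar E$ is injective. Hence every subsheaf $\mc B\subset\mc A_N$ has rank at most $r^2$ and satisfies $N\deg\mc B\le\delta(\bar E)$. If the sections of $\mc B$ commute with each other, its rank is at most $\lfloor r^2/4\rfloor+1$.
\end{lem}

\begin{proof}
Let $b_i$ be linearly independent in the generic fiber of $\mc A_N$. Suppose that they are dependent in $\End\bar E$, and take a shortest relation $\sum c_ib_i=0$ with $c_1=1$. Commuting it with $\na^{[m]}$ for $m=1,\dots,N-1$ in turn gives the shorter relations $\sum(\der^{[m]}c_i)b_i=0$. So $\der^{[m]}c_i=0$ for $0<m<N$. Thus the $c_i$ are $N$-th powers, a contradiction.

The last claim is the Schur--Jacobson bound \cite{Ja}: a space of commuting $r\times r$ matrices over a field has dimension at most $\lfloor r^2/4\rfloor+1$.
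\end{proof}

Put $T=T_{\bar X}(-D)$. Let $\mc W$ be the restriction to $\bar X$ of the sheaf of vector fields on $\mc X$ tangent to $\mc D$. We have an exact sequence
\begin{equation}\label{W}
0\to T\to\mc W\to\OO^d\to0 .
\end{equation}
It is split on the two charts by the fields $\der_j^U$ and $\der_j^V$, and $\der_j^U-\der_j^V=v_j\der$. By versality the connecting map $k^d\to H^1(T)$ is onto.

\begin{defn}
A \emph{symbol of level $N$} is an $\OO$-linear map $\psi:\mc W\to\mc A_N$ that is nonzero on $T$. It is \emph{commutative} if its values commute with each other.
\end{defn}

For the systems of Theorem \ref{thm S} our symbols will have one more property:
\begin{equation}\label{extra}
\begin{gathered}
\psi(T)\text{ is traceless, and at each point $x=0$ of $D$}\\
\text{the value of $\psi(x\der)$ in $\End\bar E$ is nilpotent.}
\end{gathered}
\end{equation}

\subsection{The symbol in degree $p$}

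\begin{thm}\label{thm p}
Assume \eqref{H}. Suppose that the $p$-curvature of $\bar E$ is nonzero and that the deformation is integral up to degree $p$. Then the $p$-curvature extends to a symbol of level $p$. This symbol is commutative if $\bar E$ is simple and $p\nmid r$. It satisfies \eqref{extra} for the systems of Theorem \ref{thm S}.
\end{thm}

\begin{proof}
The $p$-curvature is the map $\psi:T\to\mc A_p$ with $\psi(\der)=\na^p$.

Take $\phi_U,\phi_V$ as in Definition \ref{defn int}. Suppose that they are integral in all degrees below some $l\le p$. Let $a,b,S_\beta$ be the coefficients in $\phi_U,\phi_V,S$ of a monomial $t^\beta$ of degree $l$. Since $S$ is integral in degrees below $p$, the integrality of \eqref{model} shows that
\[
[\na,a],\qquad[\na,b],\qquad a-b+S_\beta
\]
are integral. We may multiply $\phi_U$ and $\phi_V$ on the right by $1-t^\beta e$, for any horizontal endomorphism $e$ of $E_L$, without changing \eqref{model}. By Lemma \ref{lem lift} and induction we may therefore assume that $\phi_U,\phi_V$ are integral in degrees below $p$.

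Now let $t^\beta=t_j^p$. Then $S_\beta-v_j^p\na^{[p]}$ is integral, and so is $pS_\beta$. Apply Lemma \ref{lem lift} to $pa$ and $pb$. We obtain integral sections $pa-e$ and $pb-e$, whose reductions $\psi_j^U$ and $\psi_j^V$ are horizontal. Since $(p-1)!\equiv-1$, they satisfy
\[
\psi_j^U-\psi_j^V=v_j^p\,\na^p .
\]
So $\der_j^U\mapsto\psi_j^U$, $\der_j^V\mapsto\psi_j^V$ extends $\psi$ to $\mc W$.

Sections of $\mc A_p$ commute with $\na$, hence with $\psi(T)$. Therefore $[\psi_i^U,\psi_j^U]$ and $[\psi_i^V,\psi_j^V]$ glue to a traceless horizontal endomorphism of $\bar E$. It is zero if $\bar E$ is simple and $p\nmid r$.

Finally, the trace of the $p$-curvature is the $p$-curvature of $\det E$. At a point of $D$ with residue $\rho$, the value of $\psi(x\der)$ is $\rho^p-\rho$. This gives \eqref{extra}.
\end{proof}

\subsection{Symbols of higher level}

In degree $p^s$ the same computation gives sections that commute with $\na$, but not necessarily with the higher $\na^{[m]}$. We avoid this difficulty by working on the total space.

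\begin{thm}\label{thm N}
Assume that $\bar E$ is simple and $p\nmid r$. Suppose that the deformation is integral and $\nu<\infty$. Then there is a commutative symbol of some level $N\le\nu$. For an integral solution of the equations in Theorem \ref{thm S}, it can be chosen to satisfy \eqref{extra}.
\end{thm}

\begin{proof}
\emph{Step 1. The derivatives in $t$ are integral.}
Let $\mc E$ be the bundle over $R[[t]]$ given by \eqref{model}. Fix a point $x_0\in W(R)$. Multiplying $\phi_U,\phi_V$ by a common element of $1+(t)L[[t]]$, we arrange that $\det\phi_V(x_0)=1$. Write
\[
\phi_U\circ\der_j\circ\phi_U^{-1}=\der_j+a_j^U,\qquad
\phi_V\circ\der_j\circ\phi_V^{-1}=\der_j+a_j^V .
\]
Then $\tr a_j^V(x_0)=0$. By flatness and \eqref{Sid},
\begin{gather*}
[\na^U,a_j^U]=\der_j(\na^U),\qquad [\na^V,a_j^V]=\der_j(\na^V),\\
a_j^US'-S'a_j^V=(\der_jv)\,S'\na^V-\der_j(S').
\end{gather*}
The right-hand sides are integral. Suppose that $a_j^U,a_j^V$ are integral in degrees below $l$. Then their coefficients at a monomial of degree $l$ satisfy the hypotheses of Lemma \ref{lem lift}, so they are integral up to a common scalar. That scalar lies in $R$, because the trace at $x_0$ is zero and $p\nmid r$. By induction $\mc E$ has a flat logarithmic connection on the total space, defined over $R$.

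\emph{Step 2. The first denominator.}
On an open part of either chart missing $\mc D$, take coordinates $(\xi_0,\dots,\xi_d)=(x,t_1,\dots,t_d)$. Let $\na_0,\dots,\na_d$ be the corresponding commuting derivatives on $\mc E$. The Taylor isomorphism
\[
\varepsilon=\sum_\alpha h^\alpha\,\na_0^{[\alpha_0]}\cdots\na_d^{[\alpha_d]}
\]
does not depend on the coordinates. A change of coordinates replaces $h$ by an integral power series $h'=Jh+\cdots$ with $J$ invertible. So the least degree $N$ in $h$ in which $\varepsilon$ is not integral is well defined. As in Lemma \ref{lem nu}, it does not depend on the open set.

Setting $t=0$ shows that $N\le\nu$. In degree $N$ only the pure terms $h_i^N\na_i^{[N]}$ can fail to be integral, since the others are products of terms of lower degree. As in Lemma \ref{lem nu}, $N=p^s$ with $s\ge1$.

Let $c\in\pi R$ have the least valuation for which $c\,\varepsilon$ is integral in degree $N$. Put $\Psi_i=c\na_i^{[N]}\bmod\pi$. By the Leibniz rule $\Psi_i$ is $\OO$-linear, and
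\[
c\,\varepsilon\equiv\sum_i h_i^N\Psi_i\pmod{\pi,\ (h)^{N+1}} .
\]
Modulo the same ideal we have $(h'_i)^N\equiv\sum_jJ_{ij}^Nh_j^N$. Therefore the rule
\[
\Psi\Big(\sum_i f_i\frac{\der}{\der\xi_i}\Big)=\sum_i f_i^N\Psi_i
\]
is independent of the coordinates. It defines a nonzero map $\Psi$ from vector fields on $\mc X-\mc D$ to endomorphisms of $\bar{\mc E}$.

The map $\Psi$ is regular on vector fields tangent to $\mc D$. Indeed, let $x$ be a local equation of $D$ in a chart. The operators $c\binom{x\na_0}N=c\,x^N\na_0^{[N]}$ and $c\na_j^{[N]}$, $j\ge1$, have no poles on $\mc D$ and are integral away from $\mc D$. Hence they are integral.

The $\Psi_i$ commute with each other and with $\na_0^{[m]}$, $m<N$, because they do so before reduction.

\emph{Step 3. The initial term.}
Order the monomials in $t$ by degree and then lexicographically. Let $t^\beta$ be the least monomial occurring in $\Psi$, and let $\psi$ be its coefficient. The gluing of the charts is the identity at $t=0$, so $\psi$ is a well defined nonzero map from $\mc W$ to $\End\bar E$. It satisfies $\psi(fw)=f^N\psi(w)$.

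The operators $\na_0^{[m]}$ are $k[[t]]$-linear. The coefficient of $t^\beta$ in $[\na_0^{[m]},\Psi_i]=0$ thus shows that $\psi$ takes values in $\mc A_N$. The coefficient of $t^{2\beta}$ in $[\Psi_i,\Psi_j]=0$ shows that these values commute.

\emph{Step 4. The map $\psi$ is nonzero on $T$.}
Restrict $\mc E$ to the section $x=x_0$ of $\hat V$. For $j\ge1$ let $G_m$ be the matrix of $\na_j^{[m]}$ applied to a constant frame there. Since $\tr a_j^V(x_0)=0$, we have $\det\sum G_mh^m=1$. The coefficient of $h^N$ shows that $\tr G_N$ is integral. Hence $\tr\Psi_j$ vanishes at $x_0$.

If $\psi(T)=0$, then $\psi$ factors through $\OO^d$. Each $\psi(\der_j)$ is then a global horizontal endomorphism, hence a scalar. Its trace is zero, so $\psi=0$. This contradiction shows that $\psi$ is a symbol.

\emph{Step 5. Schlesinger equations.}
Here we take for $\mc E$ the connection \eqref{tot}. Its determinant is trivial, so the argument of Step 4 gives $\tr\Psi=0$ everywhere. The residue $\rho(t)$ along a component of $\mc D$ has the constant eigenvalues $\pm\theta_i/2\in\Z_p$. So the restriction $c\binom{\rho(t)}N\bmod\pi$ of $\Psi(x\der)$ to that component has square zero. The coefficient of $t^{2\beta}$ gives \eqref{extra}.
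\end{proof}

\section{Nonexistence of symbols}\label{sec 4}

\subsection{A degree estimate}

\begin{lem}\label{lem deg}
Let $\mc A$ be a vector bundle on $\bar X$ with a nonzero section $1$. Let $\psi:\mc W\to\mc A$ be nonzero on $T$. Let $\mc B\subset\mc A$ be the saturation of $\OO\cdot1+\psi(\mc W)$, and let $\kappa+1$ be its rank. Then
\[
\deg\mc B\ \ge\ g-\kappa .
\]
\end{lem}

\begin{proof}
Let $\mc L\subset\mc B$ be the saturation of $\psi(T)$, and put $\mc Q=\mc B/\mc L$. By \eqref{W} the bundle $\mc Q$ is generically generated by global sections. So it contains $\OO^\kappa$ with a quotient of length $\deg\mc Q$, and
\[
h^0(\mc Q)\le\deg\mc Q+\kappa .
\]
By versality the map $H^1(T)\to H^1(\mc W)$ is zero. The map $H^1(T)\to H^1(\mc L)$ is onto, since $\mc L/\psi(T)$ is a torsion sheaf. Hence $H^1(\mc L)\to H^1(\mc B)$ is zero, and the sequence
\[
0\to H^0(\mc L)\to H^0(\mc B)\to H^0(\mc Q)\to H^1(\mc L)\to0
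\]
is exact. By the Riemann--Roch theorem,
\[
\deg\mc L+1-g=h^0(\mc B)-h^0(\mc Q)\ge1-\deg\mc Q-\kappa .\qedhere
\]
\end{proof}

\subsection{Curves of large genus}

Lemmas \ref{lem Wr} and \ref{lem deg} give the following.

\begin{cor}\label{cor big}
If $\delta(\bar E)<p\,(g-r^2+1)$, there is no symbol of any level. If $\delta(\bar E)<p\,(g-\lfloor r^2/4\rfloor)$, there is no commutative symbol of any level. \qed
\end{cor}

\begin{proof}[Proof of Theorem \ref{thm C}]
If $\nu=\infty$, the deformation is integral by Lemma \ref{lem easy}. If it is integral and $\nu<\infty$, then Theorem \ref{thm N} contradicts Corollary \ref{cor big}.
\end{proof}

\subsection{Painlev\'e VI and Garnier systems}

\begin{lem}\label{lem Gar}
Consider a system as in Theorem \ref{thm S}, and assume \eqref{dig} for one value of $s$. Then there is no commutative symbol of level $N=p^s$ satisfying \eqref{extra}.
\end{lem}

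\begin{proof}
Let $\psi$ be such a symbol, and let $\mc B,\mc L\subset\mc A_N$ be as in Lemma \ref{lem deg}. The rank of $\mc B$ is at most $2$ by Lemma \ref{lem Wr}. Since $\mc L$ is traceless and $p$ is odd, $\mc B=\OO\oplus\mc L$. So $\deg\mc L\ge-1$. Simplicity gives $H^0(\mc L)=0$, and hence $\mc L=\OO(-1)$.

The inclusion $F^*\mc L\to\End\bar E$ is thus a traceless matrix $b$ of binary forms of degree $N$. As $T=\OO(1-n)$, the restriction of $\psi$ to $T$ is $P^Nb$ for a nonzero binary form $P$ of degree $n-2$.

The scalar $b^2=-\det b$ is locally a section of $\mc A_N$. So $\det b$ is the $N$-th power of a quadratic form. If it is nonzero, then $P^{2N}\det b$ has at most $n$ distinct zeros. But by \eqref{extra} it vanishes at the $n+1$ points of $D$. Therefore $b$ is nilpotent.

We compute the order of vanishing $e$ of $b$ at a point with local coordinate $x$. Write $b=x^e(b_0+O(x))$ with $b_0\ne0$. We have $e<N$, because $\mc L$ is saturated in $\mc A_N$. Let $\rho$ be the residue of the connection there and $\pm\theta/2$ its eigenvalues; away from $D$ take $\rho=0$ and $\theta=0$.

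The operator $\sum_{m<N}u^mx^m\na^{[m]}$ commutes with $b$. Modulo $u^N$ it is semilinear for the substitution $x\mapsto(1+u)x$. At $x=0$ it equals $M=\sum_{m<N}\binom\rho m u^m$. Hence
\[
(1+u)^eMb_0=b_0M\quad\text{over }k[u]/(u^N).
\]
In a basis where $b_0=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, this says that $M_{21}=0$ and $M_{22}=(1+u)^eM_{11}$. On the other hand, $\rho$ can be made triangular over $R$. By the Jordan--H\"older theorem, $M_{11}$ and $M_{22}$ are $(1+u)^{\theta/2}$ and $(1+u)^{-\theta/2}$ in some order. The element $1+u$ has order $N$ in $k[u]/(u^N)$, so $e=[\pm\theta]_s$.

Dividing $b$ by the greatest common divisor of its entries leaves a nowhere vanishing nilpotent matrix of binary forms. Such a matrix has the shape
$\left(\begin{smallmatrix}f_1f_2&-f_1^2\\ f_2^2&-f_1f_2\end{smallmatrix}\right)$, so its degree is an even number $2l$. Thus $\sum_i[\pm\theta_i]_s=N-2l$ for some choice of signs. This contradicts \eqref{dig}.
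\end{proof}

\begin{proof}[Proof of Theorem \ref{thm S}]
If $\nu=\infty$, the $A_i(z)$ are integral by Lemma \ref{lem Sch}. If they are integral and $\nu<\infty$, then Theorem \ref{thm N} contradicts Lemma \ref{lem Gar}.
\end{proof}

\begin{rem}
Take $n=3$ and $A_i=\left(\begin{smallmatrix}-1/4&I_i\\0&1/4\end{smallmatrix}\right)$ with $I_1+I_2+I_3=0$. Then \eqref{Sch} is the system of KZ equations studied in \cite{VZ}. For $p\ge5$ every sum in \eqref{dig} is at least $2p^s-3>p^s$, and the reduction is simple if $I(a)\not\equiv0 \bmod\pi$. Theorem \ref{thm S} says that $I(z)$ is integral if and only if the differential $\sum_iI_i(a)\,y\,dx/(x-a_i)$ on the curve $y^2=\prod(x-a_i)$ has an integral local primitive. This is the classical equivalence with which we began.
\end{rem}

\subsection{Integrality up to degree $p$}

\begin{thm}\label{thm one}
Assume \eqref{H}, and let the deformation be integral up to degree $p$. The $p$-curvature of $\bar E$ is zero in each of the following cases:
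\begin{enumerate}
\item[(a)] $\delta(\bar E)<p\,(g-r^2+1)$;
\item[(b)] the assumptions of Theorem \ref{thm C} hold;
\item[(c)] the assumptions of Theorem \ref{thm S} hold, with \eqref{dig} required only for $s=1$.
\end{enumerate}
It is nilpotent if $\bar E$ is simple, $r\le g$, and $p>r^2$.
\end{thm}

\begin{proof}
Cases (a)--(c) follow from Theorem \ref{thm p}, Corollary \ref{cor big}, and Lemma \ref{lem Gar}.

For the last claim, suppose that the $p$-curvature is not nilpotent. The values of the symbol of Theorem \ref{thm p} generate a commutative subalgebra of the generic fiber of $\mc A_p$. Choose a residue field of this algebra in which $\psi(T)$ is nonzero. It is the function field of a cover $f:Y\to\bar X$ of degree at most $r^2<p$, so $f$ is separable. A reduced quotient of a commutative algebra of $r\times r$ matrices has dimension at most $r$. By Lemma \ref{lem Wr}, then, $\deg f\le r$.

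Sections of $\mc A_p$ are integral over $\OO_{\bar X}$, so we obtain a map $\mc W\to f_*\OO_Y$ that is nonzero on $T$. By Lemma \ref{lem deg} the bundle $f_*\OO_Y$ has a subsheaf of degree at least $g-r+1>0$. This is impossible, since the pullback of $f_*\OO_Y$ to a Galois closure embeds in a trivial bundle.
\end{proof}

\section{Algebraicity modulo powers of $\pi$}\label{sec 5}

In this section $k$ is finite, and we allow finite unramified extensions of $R$. Choose an algebraic versal family of pointed curves over a smooth $R$-scheme. Let $H$ be the henselization of its base at the point $(\bar X,\bar D)$, so that $H\subset R[[t]]$. For the Schlesinger equations, $H$ is the henselization of $R[z]$ at $(\pi,z-a)$; its elements are algebraic power series.

We call an integral deformation \emph{algebraic modulo $\pi^l$} if its reduction is defined over $H/\pi^l$. For the Schlesinger equations we require that the entries of $A_i(z)\bmod\pi^l$ lie in $H/\pi^l$. Theorem \ref{thm A} follows from Theorems \ref{thm S}, \ref{thm C} and the next result.

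\begin{thm}\label{thm cov}
Suppose that $\nu=\infty$ and that the eigenvalues of the residues lie in $\Q\cap\Z_p$. For every $l$ there is a Galois cover $Y\to X$, \'etale over $X-D$ and tame along $D$, on which $E/\pi^l$ has, away from $D$, a frame killed by all $\na^{[m]}$, $m\ge1$. The deformation \eqref{S} is algebraic modulo $\pi^l$.
\end{thm}

We use two facts from \cite[Exp.~X, XIII]{SGA}. Tame covers of a smooth proper pointed curve extend uniquely over a henselian local base. The prime-to-$p$ fundamental group of such a curve is the same as in characteristic $0$.

A bundle with an action of all divided derivatives is called \emph{stratified}. It is \emph{trivial} if it has a frame killed by them.

\subsection{Removing the poles}

Let $m_0$ be a common denominator, prime to $p$, of the eigenvalues of the residues. Since $2g-2+\deg D>0$, there is a Galois cover $Z\to X$ of degree prime to $p$, \'etale over $X-D$, whose ramification indices over $D$ are divisible by $m_0$.

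\begin{lem}\label{lem pole}
The pullback of $E|_{X-D}$ extends to a stratified bundle $E'$ on $Z$.
\end{lem}

\begin{proof}
Let $w$ be a local equation of a section of $Z$ over $D$, and put $\vartheta=w\na_{\der/\der w}$. On each space $(E_Z/w^jE_Z)\otimes L$ the operator $\vartheta$ has integer eigenvalues. By Lemma \ref{lem nu} the operators $\binom\vartheta m$ are bounded in $m$, and then so are the $\binom{\vartheta-\lambda}m$ for $\lambda\in\Z$. On a Jordan block of size $2$ with eigenvalue $\lambda$, the latter would have the entry $\pm1/m$. Hence $\vartheta$ is semisimple for every $j$.

Passing to the limit, we find a formal frame of eigenvectors of $\vartheta$, and therefore a horizontal frame over $L((w))$. So the connection extends without poles to $Z_L$. We now have a stratified bundle outside finitely many closed points of the regular surface $Z$. Its reflexive extension $E'$ is locally free and is preserved by the divided derivatives.
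\end{proof}

\subsection{Trivializing covers}

The following argument is known; compare \cite{EK}.

\begin{lem}\label{lem fin}
A stratified bundle on a smooth projective curve over a finite field $\mathbb F_q$ becomes trivial on a finite \'etale cover.
\end{lem}

\begin{proof}
Let $F_q$ be the $q$-th power Frobenius. By Katz's theorem \cite[Theorem 1.3]{Gi}, a stratified bundle is the same as a sequence of vector bundles $E_j$, $j\ge0$, with isomorphisms $E_j\cong F_q^*E_{j+1}$. The $E_j$ have degree $0$, and the slopes of their subsheaves are bounded above. So they fall into finitely many isomorphism classes, and one bundle $M$ occurs infinitely often.

This $M$ is isomorphic to its pullback under a power of $F_q$. By the theorem of Lange and Stuhler \cite{LS}, such a bundle becomes trivial on a finite \'etale cover. On that cover all the $E_j$ are trivial. The injections $H^0(E_{j+1})\to H^0(E_j)$ are then bijective. So every global section of $E_0$ comes from all the $E_j$, and is killed by the divided derivatives.
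\end{proof}

Suppose that on an \'etale cover of $Z$ we have a section $e$ of $E'/\pi^l$ killed by the divided derivatives. Its local lifts to $E'/\pi^{l+1}$ form a torsor under $\bar E'$. This torsor defines an extension of stratified bundles
\[
0\to\bar E'\to M\to\OO\to0
\]
on the special fiber. By Lemma \ref{lem fin} the extension splits on a further \'etale cover. There $e$ has a lift killed by the divided derivatives.

By induction each $E'/\pi^l$ becomes trivial on an \'etale cover of $Z$. Its Galois closure over $X$ is the cover $Y$ of Theorem \ref{thm cov}.

\subsection{The algebraic model}\label{sec alg}

We may assume that $Y$ is geometrically connected, with group $G$. Put $\Lambda=R/\pi^l$, and let $M$ be the $\Lambda$-span of the frame just found. It is a representation of $G$, and $E/\pi^l=(\OO_Y\otimes M)^G$ away from $D$. Extend $Y$ to a cover $\mc Y$ of the family over $H$, and put
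\[
\mc F=(\OO_{\mc Y}\otimes M)^G .
\]
Away from the marked sections this is a bundle with connection over $H/\pi^l$.

Let $x$ be a local equation of a marked section in the algebraic family. By Abhyankar's lemma, the cover is given formally along it by a root $w$ of $x$. The completion of $\mc F$ is then $(M\otimes H((w)))^I$, where $I$ is the inertia group. It contains $(M\otimes\Lambda((w)))^I$, which contains the completion $E_0$ of $E/\pi^l$. We extend $\mc F$ across the section by the free $(H/\pi^l)[[x]]$-module spanned by $E_0$, using formal gluing \cite{BL}.

It remains to compare $\mc F$ with \eqref{S}. By uniqueness of extensions of tame covers, the $t$-adic completion of $\mc Y$ is constant over $\hat U$ and $\hat V$. The two parts are glued by $\sum v^m\der^{[m]}$ acting on $\OO_Y$. This induces $S$ on $(\OO_Y\otimes M)^G$, so the two bundles agree away from $\mc D$.

Near $\mc D$ the algebraic local equation differs from the constant one of the chart by a substitution $x\mapsto(1+u)x$ with $u\in(t)$. The two extensions therefore differ by $\sum u^mx^m\na^{[m]}$, which preserves the lattice by Lemma \ref{lem nu}. So they agree as well.

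For the Schlesinger equations, $\mc F$ is trivial on the closed fiber and hence is trivial. Use the local equation $1/x$ at $\infty$, and choose the frame of $\mc F$ that is constant there. By the proof of Lemma \ref{lem Sch}, the residues in this frame are $-A_i(z)\bmod\pi^l$. So their entries lie in $H/\pi^l$. Theorem \ref{thm cov} is proved. \qed

\begin{rem}
Integral deformations come in large families. Let $D=\emptyset$ and let $k$ be algebraically closed. A continuous representation $\varrho:\pi_1(\bar X)\to GL_r(R)$ defines a connection with integral solutions, hence an integral deformation. Suppose that $\bar\varrho$ is irreducible and factors through an ordinary cover of degree prime to $p$. Its lifts are unobstructed, and they depend on $\dim H^1(\pi_1(\bar X),\End\bar\varrho)=r^2(g-1)+1$ parameters. This is half the dimension of the moduli space of connections, just as the unit root subbundle has half the rank of $H^1$.
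\end{rem}

\section{All primes at once}\label{sec 6}

\subsection{Rational exponents}

\begin{lem}\label{lem dig}
If the $\theta_i$ are rational and satisfy \eqref{rat}, then \eqref{dig} holds for all large $p$ and all $s\ge1$.
\end{lem}

\begin{proof}
Let $\theta\notin\Z$ have denominator $m$, and let $p>m(|\theta|+1)$. Then $m[\theta]_s=m\theta+jp^s$ for an integer $j\ge0$. Here $j\ne0$, because $\theta\notin\Z$. So $[\theta]_s\ge p^s/m-|\theta|$. By \eqref{rat} all the sums in \eqref{dig} exceed $p^s$ when $p$ is large.
\end{proof}

\subsection{Proof of Theorem \ref{thm G}}

Choose a finitely generated domain $\mc R$, smooth over $\Z$, over which the data and the charts of Section \ref{sec 2} are defined. Conditions (i)--(iii) are understood at every minimal prime $\mathfrak p$ over $p\mc R$. The ring $\mc R_{\mathfrak p}$ is a discrete valuation ring with uniformizer $p$. Embed it in a complete one, $R$, with the same uniformizer and algebraically closed residue field.

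Inverting an element of $\mc R$ loses only finitely many such $\mathfrak p$. So we may assume that the de Rham cohomology of $\End E$ is free over $\mc R$. Then \eqref{H} holds, and in cases (b), (c) the reduction is simple. We may also assume that $\End E$ is a subbundle of a sum of copies of one line bundle. Then $\delta(\bar E)$ is bounded independently of $\mathfrak p$. Now Theorem \ref{thm one} and Lemma \ref{lem dig} show that (ii) implies (i) for large $p$.

If (i) holds, then $\na^{[p]}$ is integral, so $\nu\ge p^2$ by Lemma \ref{lem nu}. Lemmas \ref{lem easy} and \ref{lem Sch} give (iii). Clearly (iii) implies (ii). \qed

\subsection{The Lam--Litt conjecture}

\begin{proof}[Proof of Corollary \ref{cor G}]
By Eisenstein's theorem, only the implication from the third property to algebraicity needs proof. The third property gives (ii) for almost all $p$, so almost all $p$-curvatures vanish. The Grothendieck--Katz conjecture then makes the monodromy finite. For finite monodromy the construction of Section \ref{sec alg}, with a field of characteristic $0$ in place of $\Lambda$, shows that the deformation is algebraic.

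Case (a) covers every initial condition in genus $g\ge r^2$. The other direction of the equivalence is the result of \cite[\S1.2]{LL1} quoted in the introduction.
\end{proof}

\begin{cor}\label{cor U}
In cases {\rm(a)--(c)} of Theorem \ref{thm G}, the Lam--Litt conjecture holds for the deformation of $(E,\na)$ under any of the following conditions:
\begin{enumerate}
\item[(1)] some local monodromy has infinite order;
\item[(2)] the identity component of the differential Galois group is solvable;
\item[(3)] $r=2$ and the pointed curve $(X,D)$ is generic.
\end{enumerate}
In case {\rm(1)} the deformation is not algebraic, and it fails to be $p$-integral up to degree $p$ for infinitely many $p$.
\end{cor}

\begin{proof}
If almost all $p$-curvatures vanish, the local monodromies have finite order by \cite[Theorem 13.0]{K1}. This gives (1). The Grothendieck--Katz conjecture is known in case (2) by \cite{An,Bo}, and in case (3) by \cite[Theorem 1.1]{PSW}.
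\end{proof}

\section{Concluding remarks}

\subsection{The role of the assumptions}

Condition \eqref{dig} cannot be omitted. Take
\[
A_1=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
A_2=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad A_3=0 .
\]
The solution of \eqref{Sch} is $A_i(z)=\lambda^{-A_\infty}A_i\lambda^{A_\infty}$ with $\lambda=(z_1-z_2)/(a_1-a_2)$, and it is integral for odd $p$. The system \eqref{Fu} does not have integral solutions, because the matrices $\binom{-A_1}m$ are unbounded. Here $\theta=(0,0,0,2)$, and $[-2]_s=p^s-2$ violates \eqref{dig}.

Some bound on the rank is also needed. The Kodaira--Parshin construction gives Picard--Fuchs equations of large rank with infinite monodromy and algebraic isomonodromic deformation, see \cite{LaL}. Infinitely many of their $p$-curvatures are nonzero by \cite{K2}. We do not know how far the bound $2\sqrt g$ is from the best one.

\subsection{A question}

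When \eqref{dig} fails, the proof of Lemma \ref{lem Gar} still describes the symbol: it is nilpotent and spans the line bundle $\OO(-1)$. It is natural to ask whether the conclusion of Theorem \ref{thm A} survives. Is every solution of Painlev\'e~VI with exponents in $\Q\cap\Z_p$ and Taylor coefficients in $\Z_p$, at a point that is nonsingular modulo $p$, algebraic modulo every power of $p$?

\end{document}
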